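\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=0.9in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}

\title[Instability of constant states]{Compressible Navier-Stokes equation with small bounded initial data\\ \small{Unbounded growth of the amplitude}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Wang, Yu and Zhang proved that constant states of the 1-D full compressible Navier-Stokes equation are stable under perturbations that are small in $BV\cap L^1$. We show that they are unstable in $L^\infty$. For every polytropic gas and all $\delta,M>0$, there is a smooth, compactly supported perturbation of amplitude at most $\delta$ whose solution attains density, velocity and temperature larger than $M$. The same holds for smooth solutions of the Euler equation. Consequently the Glimm-Lax theorem has no analogue for the full Euler equation: there are continuous data, arbitrarily close to a constant, with no bounded entropy solution on any time interval. The main step is to construct a cascade in which weak entropy layers amplify a compression wave and the nonlinearity refocuses it to a smaller scale.
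\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the flow of a viscous, heat-conducting gas on the line. In the Lagrangian mass coordinate, the specific volume $v$, the velocity $u$ and the temperature $\theta$ satisfy
\begin{equation}\label{NS}
\left\{\begin{aligned}
&v_t-u_x=0,\\
&u_t+p_x=\Big(\frac{\mu u_x}{v}\Big)_x,\\
&\Big(e+\frac12u^2\Big)_t+(pu)_x=\Big(\frac{\kappa\theta_x}{v}+\frac{\mu uu_x}{v}\Big)_x,
\end{aligned}\right.
\qquad p=\frac{K\theta}{v},\quad e=c_v\theta.
\end{equation}
Here $K,c_v,\mu,\kappa$ are positive constants, and $\gamma=1+K/c_v$. Setting $\mu=\kappa=0$ gives the full Euler equation. We write $Z=(v,u,\theta)$ and $\bar Z=(1,0,1)$, and $\|\cdot\|_{BV}$ denotes the total variation.

If $Z_0-\bar Z\in H^1$ and $v_0,\theta_0$ are positive, \eqref{NS} has a unique global solution \cite{Ka}, which is smooth for smooth data and converges to $\bar Z$ as $t\to\infty$ \cite{LL}. Following the work of Liu and Yu \cite{LiuYu} on isentropic flow, Wang, Yu and Zhang obtained a stability theorem for discontinuous data.

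\begin{proposition}[Global stability, \cite{WYZ}]\label{P1}
If $\|Z_0-\bar Z\|_{L^1}+\|Z_0\|_{BV}\le\delta$ with $\delta$ small, then \eqref{NS} has a global weak solution, and $\|Z(\cdot,t)-\bar Z\|_{L^\infty}\le C\delta(1+t)^{-1/2}$.
\end{proposition}

The regularity required of $u_0$ and $\theta_0$ was lowered in \cite{CHHN}. Since the conclusion concerns only the amplitude, it is natural to ask whether small amplitude of the data is enough to keep the solution small, or at least bounded. By scaling, this is the question of $L^\infty$ estimates that are independent of the viscosity, whose absence is a basic obstacle in the inviscid limit; see \cite{CKV}.

For the Euler equation the question is a classical one. Glimm's theorem \cite{G} requires small total variation. For genuinely nonlinear $2\times2$ systems, such as isentropic flow, Glimm and Lax \cite{GL} showed that small amplitude suffices; see also \cite{BCM}. For the full Euler equation, the amplitude bounds of Temple and Young \cite{TY1} and of Chen, Young and Zhang \cite{CYZ} involve the total variation of the entropy. Growth of the variation or of the amplitude is known for specially designed $3\times3$ systems \cite{JMR,Y,J,BJ}. To our knowledge it has been open whether, in gas dynamics, the amplitude of the data controls that of the solution. We show that it does not.

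\begin{theorem}[Main Theorem: Instability in $L^\infty$]\label{T1}
For all $\delta,M>0$ there are data with $Z_0-\bar Z\in C_c^\infty(\R)$ and
\begin{equation}\label{small}
\|Z_0-\bar Z\|_{L^\infty}+\|u_0\|_{BV}+\|p_0\|_{BV}\le\delta,
\end{equation}
such that the global smooth solution of \eqref{NS} satisfies, at some time $T>0$,
\begin{equation}\label{large}
\min\Big\{\frac1{v(0,T)},\ u(0,T),\ \theta(0,T)\Big\}\ge M.
\end{equation}
Given an integer $N\ge0$ and $1<s\le\infty$, one can also require $\|\partial_xZ_0\|_{W^{N,s}}\le\delta$.
\end{theorem}

The growth is an inviscid effect, and it takes place before any shock forms.

\begin{theorem}[Smooth Euler flows]\label{T2}
For all $\delta,M>0$ the Euler equation has a $C^\infty$ solution on a strip $\R\times[0,T]$, equal to $\bar Z$ for large $|x|$, which satisfies \eqref{small} and \eqref{large}.
\end{theorem}

We call a solution \emph{bounded} if its values lie in a compact subset of $\{v>0,\ \theta>0\}$.

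\begin{corollary}\label{C1}
Let $\delta>0$.
\begin{enumerate}
\item There is a continuous datum with $Z_0-\bar Z$ compactly supported and $\|Z_0-\bar Z\|_{L^\infty}\le\delta$ for which the Euler equation has no bounded entropy solution on $\R\times[0,T]$, for any $T>0$.
\item There is a smooth datum with $Z_0\to\bar Z$ as $|x|\to\infty$ and $\|Z_0-\bar Z\|_{L^\infty}\le\delta$ for which \eqref{NS} has no bounded classical solution on $\R\times[0,\infty)$.
\end{enumerate}
\end{corollary}

\begin{remark}
In Theorems \ref{T1} and \ref{T2} only the entropy has large variation. Thus smallness of $\partial_xZ_0$ in $L^1$, as in Proposition \ref{P1}, cannot be traded for smallness of the amplitude together with smallness of $\partial_xZ_0$ in $L^s$, $s>1$. The flows of Theorem \ref{T2} can also be extended periodically in $x$. The variation and the $L^1$ norm of our perturbations are not bounded as $M\to\infty$, so we say nothing about data in a fixed bounded subset of $BV$.
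\end{remark}

The mechanism is as follows. In a smooth Euler flow the entropy depends only on $x$ and acts as an acoustic impedance. Consider a stack of layers with $n$ interfaces of contrast about $n^{-1/2}$. A weak compression ramp that crosses it directly is reduced by a factor close to $e^{-1/2}$. The waves reflected twice inside a single layer add up to a delayed copy of the same size. Together they form a ramp which is $2e^{-1/2}\approx1.21$ times as high as the incident one. We let the upper part of this ramp, which is as high as the incident wave, focus onto a second and much thinner stack. The lower part runs ahead and raises the ambient pressure there. The process then repeats at the smaller scale. Every wave stays weak relative to the ambient pressure, while that pressure grows geometrically.

Several ingredients have earlier sources. Zababakhin \cite{Z} proposed, on physical and numerical grounds, that strong shocks cumulate in self-similar stacks of light and heavy layers. Castro and Zuazua \cite{CZ} constructed linear waves that concentrate in rough media. The transfer functions of layered media and the importance of short multiples are known from seismology \cite{Go,OA}. Temple and Young \cite{TY2} studied the Euler equation across entropy layers with $x$ as the evolution variable, as we do.

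The paper proceeds as follows. Section \ref{S2} collects three lemmas on classical solutions. Section \ref{S3} analyzes one stack at the linear level. Section \ref{S4} constructs the nonlinear cascade and proves Theorem \ref{T2}. Section \ref{S5} restores the dissipation and proves Theorem \ref{T1} and Corollary \ref{C1}.

\section{Preliminary}\label{S2}

\subsection{The Euler equation in a layered medium}
Let $\beta=(\gamma+1)/(\gamma-1)$. In a $C^1$ Euler flow $pv^\gamma$ depends only on $x$, so we may write
\begin{equation}\label{vars}
p=Kw^{\beta+1},\qquad v=m(x)^2w^{1-\beta},\qquad\theta=m(x)^2w^2.
\end{equation}
We measure $u$ in units of $\sqrt{K(\beta^2-1)}$ and $t$ in units of $1/\sqrt{K\gamma}$. The Euler equation is then equivalent to
\begin{equation}\label{E}
u_t+w^\beta w_x=0,\qquad m^2w_t+w^\beta u_x=0.
\end{equation}
With $r=u+mw$, $l=u-mw$ and $c=w^\beta/m$, it reads
\[
r_t+cr_x=cm'w,\qquad l_t-cl_x=cm'w.
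\]
A \emph{medium on $[-W,0]$} is a smooth positive function $m$ that equals $1$ outside $(-W,0)$. For $\lambda,\Lambda>0$, system \eqref{E} is invariant under
\begin{equation}\label{sym}
m\mapsto m(\Lambda x),\qquad (w,u)\mapsto(\lambda w,\ \lambda u+\lambda-1)(\Lambda x,\Lambda\lambda^\beta t).
\end{equation}
This transformation preserves the relation $u=w-1$.

\subsection{Stability and linearization}
We use the classical $C^1$ theory of one-dimensional hyperbolic systems \cite{LY}. It provides local existence, uniqueness and finite speed of propagation. It also shows that a solution can be continued, and keeps the smoothness of its data, as long as its $C^1$ norm stays bounded.

\begin{lemma}\label{Lstab}
Consider $\partial_yz_i+\lambda_i\partial_sz_i=h_i$, $i=1,2$. Here $\lambda_i,h_i$ are smooth functions of $(y,s,z)$ and of finitely many parameters, and are independent of $s$ for large $|s|$. Let $z$ be a $C^1$ solution on $[0,Y]\times\R$ such that $z_s$ has compact support. If the parameters are changed slightly and the data at $y=0$ are changed slightly in $C^1$, the solution still exists on $[0,Y]\times\R$ and is close to $z$ in $C^1$.
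\end{lemma}

\begin{proof}
Let $z^k$ correspond to convergent parameters and data. As long as $|z^k_s|\le\sup|z_s|+1$, Gronwall's inequality gives $z^k\to z$ uniformly. Hence the characteristics converge uniformly. Along the $i$-th characteristic, $\partial_sz_i$ solves an ordinary differential equation whose right side is smooth in $(y,s,z,z_s)$ and the parameters. Compare these equations along the two characteristics through a given point. Since $z_s$ is uniformly continuous,
\[
\|(z_s^k-z_s)(y)\|_\infty\le o(1)+C\int_0^y\|(z^k_s-z_s)(y')\|_\infty\,dy'.
\]
So $z_s^k\to z_s$ uniformly, and for large $k$ the assumed bound holds up to $y=Y$.
\end{proof}

We shall mostly solve \eqref{E} \emph{sideways}, that is, from data on a vertical line and toward decreasing $x$. For a constant $w_0$ and a signal $f(t)$, let $\Phi=(\Phi_w,\Phi_u)$ solve the linear problem
\begin{equation}\label{lin}
\partial_t\Phi_u+w_0^\beta\partial_x\Phi_w=0,\qquad m^2\partial_t\Phi_w+w_0^\beta\partial_x\Phi_u=0,\qquad\Phi(0,t)=(f(t),f(t)).
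\end{equation}
For continuous $f$ the equations are understood along characteristics.

\begin{lemma}[Linearization]\label{Llin}
Let $m$ be a medium on $[-W,0]$, and put $S=1+3^\beta W\sup m$. For every compact set $\mathcal F\subset C([-S,S])$ and every $\sigma>0$ there is $\eta_0>0$ with the following property. Let $0<h\le\eta_0$, $w_0\in[\frac12,2]$ and $f\in\mathcal F$. Let $C^1$ data on $\{0\}\times[-S,S]$ satisfy
\[
|w(0,0)-w_0|\le\eta_0,\qquad|w_t-hf|+|u_t-hf|\le\eta_0h.
\]
Then these data determine a unique $C^1$ solution of \eqref{E} on $[-W,0]\times[-1,1]$, and $|(w_t,u_t)-h\Phi|\le\sigma h$ there.
\end{lemma}

\begin{proof}
Write $(w,u)=(w,u)(0,0)+h\zeta$. Then $\zeta$ solves \eqref{lin} with $w_0$ replaced by $w(0,0)+h\zeta_w$. This system is diagonal in the variables $\zeta_u\pm m\zeta_w$, depends smoothly on the parameters $h$ and $w(0,0)$, and is linear for $h=0$.

If the claim failed along a sequence $\eta_0\to0$, we could assume that $f$ and $w_0$ converge. The data of $\zeta$ would then converge in $C^1$. Extend them to $\R$, keeping this convergence, so that they are constant outside a fixed interval. Lemma \ref{Lstab} now gives a contradiction. By the choice of $S$, the extension does not affect $[-W,0]\times[-1,1]$.
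\end{proof}

Solutions obtained in this way on overlapping time intervals agree, by uniqueness.

\subsection{Waves in a homogeneous region}
Where $m=1$, the invariants $r$ and $l$ are constant along the curves $dt/dx=w^{-\beta}$ and $dt/dx=-w^{-\beta}$, respectively. The next lemma is a form of Lax's computation \cite{La}.

\begin{lemma}\label{Lgap}
Let $m=1$ on $Q=[x_1,x_0]\times(-\infty,0]$. Prescribe $(r,l)$ on the right side of $Q$ and $r$ on its top side. Assume that the data are bounded in $C^1$, compatible to first order at the corner, and satisfy $\inf r>\sup l$. Let $t=t(x,\xi)$ be the $r$-characteristic that leaves the boundary at $x=X(\xi)$ with the value $r_0(\xi)$. Then $J=\partial_\xi t$ satisfies $r_tJ=r_0'(\xi)$ and
\begin{equation}\label{Jac}
w^{\beta/2}J\big|_x=w^{\beta/2}J\big|_{X(\xi)}+\frac\beta2r_0'(\xi)\int_x^{X(\xi)}w^{-1-\beta/2}\,dx',
\end{equation}
where the integral is taken along the characteristic. The same formulas hold for $l$. If they give a positive lower bound for $J$ in both families, the $C^1$ solution exists on all of $Q$.
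\end{lemma}

\begin{proof}
Along an $r$-characteristic we have $J_x=-\beta w^{-1-\beta}w_tJ$ and $2w_t=r_t-l_t$. Moreover $l_t=-w^\beta\,dw/dx$. Thus
\[
J_x=-\frac\beta2w^{-1-\beta}r_0'-\frac{\beta}{2w}\frac{dw}{dx}J,
\]
which is \eqref{Jac}. The computation for $l$ is the same. The invariants stay in the range of their data, and a lower bound for $J$ bounds $r_t$ and $l_t$. So the local solution can be continued.
\end{proof}

\section{Transmission through a stack of layers}\label{S3}

In this section $w_0=1$. For a medium on $[-W_0,0]$ and a signal $g$, let $\Phi$ solve \eqref{lin} with $f=g$, and set
\[
\cA g=\tfrac12(\Phi_u+\Phi_w)(-W_0,\cdot),\qquad\cB g=\tfrac12(\Phi_u-\Phi_w)(-W_0,\cdot).
\]
Thus $\cA g$ is the incident wave that produces the transmitted wave $g$, and $\cB g$ is the reflected wave. In the application these functions are time derivatives, so their integrals are amplitudes. The variables $a=(\Phi_u+m\Phi_w)/(2\sqrt m)$ and $b=(\Phi_u-m\Phi_w)/(2\sqrt m)$ satisfy
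\begin{equation}\label{ab}
a_x+ma_t=-\frac{m'}{2m}b,\qquad b_x-mb_t=-\frac{m'}{2m}a.
\end{equation}

\subsection{The transfer function}
We begin with a piecewise constant medium, with $\Phi$ continuous across the interfaces. Let $n$ be a large even integer, and define $\vartheta>0$ by $\tanh^2\vartheta=1/(n-1)$. Take $n-1$ adjacent layers in which $m$ is alternately $e^{2\vartheta}$ and $1$, beginning with $e^{2\vartheta}$. Give each layer the thickness $1/(2m)$.

Let $z$ denote the delay $g(t)\mapsto g(t-1)$. Up to a common time shift, crossing a layer from right to left acts on $(a,b)$ by $\Delta=\operatorname{diag}(1,z)$. Crossing an interface acts by one of the matrices
\[
P_\pm=\begin{pmatrix}\cosh\vartheta&\pm\sinh\vartheta\\ \pm\sinh\vartheta&\cosh\vartheta\end{pmatrix}.
\]
Hence, up to a time shift, $\cA=q(z)$ and $\cB=\tilde q(z)$, where
\[
(q,\tilde q)^{\mathsf T}=P_+\Delta P_-\Delta\cdots\Delta P_+\Delta P_-(1,0)^{\mathsf T}
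\]
and the product contains $n$ matrices $P_\pm$.

\begin{lemma}\label{Ltr}
We have $q(1)=1$ and $\tilde q(1)=0$. The Taylor coefficients of $1/q=\sum k_jz^j$ and $\tilde q/q=\sum\varrho_jz^j$ decay exponentially. For large $n$,
\[
k_0=k_1>0.6,\qquad|k_j|<0.53\quad(j\ge2),\qquad|\varrho_j|<0.53\quad(j\ge0).
\]
\end{lemma}

\begin{proof}
The values at $z=1$ follow from $P_+P_-=I$. The matrices $P_\pm$ preserve $|a|^2-|b|^2$. The matrix $\Delta$ preserves it for $|z|=1$ and does not decrease it for $|z|<1$. Therefore $|q|^2-|\tilde q|^2\ge1$ in the closed unit disk, with equality on the circle. This gives the exponential decay and, by Parseval's identity,
\begin{equation}\label{pars}
\sum_j(k_j^2+\varrho_j^2)=1.
\end{equation}
The constant term of $q$ is $\cosh^n\vartheta$. A term linear in $z$ arises by passing from $a$ to $b$ at one interface and back at the next. Thus
\[
q=\cosh^n\vartheta\,\big(1-(n-1)\tanh^2\vartheta\;z+\cdots\big)=\cosh^n\vartheta\,(1-z+\cdots).
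\]
It follows that $k_0=k_1=(1-\frac1{n-1})^{n/2}\to e^{-1/2}>0.6$. By \eqref{pars}, all other coefficients have modulus less than $\sqrt{0.28}<0.53$.
\end{proof}

\subsection{A model signal}
Put $\psi(t)=(1+t^2)^{-1}$.

\begin{proposition}\label{Pamp}
For every $\delta>0$ there are a smooth medium $m_0$ on some $[-W_0,0]$ with $1\le m_0\le1+\delta$, a Lipschitz function $g$, and constants $\alpha>0.6$ and $c_0,C>0$ such that:
\begin{enumerate}
\item $g\le\alpha$ on $\R$, $g=\alpha$ on $[\frac1{10},2]$, and $g>0$ on $(-\infty,2]$;
\item $|g|+|g'|\le C\psi$, and $t^2g(t)$ is constant for large negative $t$;
\item $c_0\psi\le\cA g\le C\psi$ and $\int_\R\cA g\le1.01$;
\item $|\cB g|\le\min\{0.9\alpha,\,C\psi\}$.
\end{enumerate}
\end{proposition}

The point is that the flat top of $g$ has area $1.9\alpha>1.14$, which exceeds the whole incident amplitude.

\begin{proof}
Fix $n$ so large that Lemma \ref{Ltr} holds and $e^{2\vartheta}\le1+\delta$. Let $f(t)$ be ten times the length of $[t-\frac1{10},t]\cap[0,1]$. Then $f\ge0$, $\int f=1$ and $\sum_{j\in\mathbb Z}f(t-j)=1$. Define
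\[
g(t)=\sum_{j\ge0}k_jf(t-j)+\sigma_0\psi_R(t),\qquad\psi_R(t)=\min\{1,R^2/t^2\},\qquad\alpha=k_0+\sigma_0,
\]
with $R\ge2$ and $\sigma_0>0$. At each $t$ the sum is a convex combination of the numbers $k_j$ and $0$. On $[\frac1{10},2]$ it involves only $k_0=k_1$. This gives (1) and (2).

For the piecewise constant medium, up to a time shift,
\[
\cA g=f+\sigma_0q(z)\psi_R,\qquad\cB g=\sum_j\varrho_jf(\cdot-j)+\sigma_0\tilde q(z)\psi_R.
\]
We have $|\psi_R'|\le2\psi_R/R$, $q(1)=1$ and $\tilde q(1)=0$. So for large $R$, $q(z)\psi_R\ge\psi_R/2$ and $|\tilde q(z)\psi_R|\le\psi_R$. Fix such an $R$ and take $\sigma_0$ small. Then (3) and (4) hold, with $\int\cA g<1.01$ and $|\cB g|\le0.535<0.9\alpha$.

Now replace each jump of $m$ by a smooth monotone transition of width $\ell$. Iterating \eqref{ab} along characteristics shows that crossing the transition is a convolution in $t$ with a matrix-valued measure. This measure has bounded total variation, is supported in an interval $|t|\le C\ell$, and has total mass $P_\pm$. Since $|g'|\le C\psi$, the smoothing changes $\cA g$ and $\cB g$ by at most $C\ell\psi$. For small $\ell$, (3) and (4) persist.
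\end{proof}

\section{The nonlinear cascade}\label{S4}

Fix $\delta$, $m_0$ and $g$ as in Proposition \ref{Pamp}, and set
\[
G(\xi)=\int_{-\infty}^\xi g,\qquad\xi_0=\frac1{10},\qquad j_0(\xi)=1-\frac{g(\xi)}\alpha\ge0,\qquad C_0=4\int_\R(2|\cB g|+\psi).
\]
In this section $C$ and $O(\cdot)$ depend only on $\gamma$, $m_0$ and $g$. We place the final time at $t=0$, and build the cascade from the innermost stack outward.

\subsection{Configurations}

\begin{definition}\label{Dconf}
An $\e$-configuration with base $w_*>0$ consists of a medium on some $[-W,0]$, $W\ge0$, with $1\le m\le1+\delta$, and a $C^1$ solution of \eqref{E} on $[-W,0]\times(-\infty,0]$, with the following properties.
\begin{enumerate}
\item[(C1)] As $t\to-\infty$, $(w,u)\to(w_*,w_*-1)$ and $(w_t,u_t)\to0$, uniformly in $x$.
\item[(C2)] On $x=0$ we have $l=-1$. The outgoing signal $\omega=w(0,\cdot)$ satisfies $\omega'>0$ and $\beta|t|\omega'\le\omega/2$. Moreover $t^2\omega'$ is bounded, and $\omega'(t+s)/\omega'(t)\to1$ as $t\to-\infty$, locally uniformly in $s$.
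\item[(C3)] On $x=-W$,
\[
r_t>0,\qquad\int_{-\infty}^0r_t\,dt\le2.1\,\e w_*,\qquad\int_{-\infty}^0|l_t|\,dt\le C_0\e w_*,\qquad\beta|t||l_t|\le1.9\,w_*.
\]
\end{enumerate}
Its \emph{gain} is $\omega(0)/w_*$.
\end{definition}

The transformation \eqref{sym} preserves these conditions and the gain, and multiplies the base by $\lambda$. For small $\e$, an $\e$-configuration with gain larger than $1$ is given by $W=0$, $w_*=1$ and $\omega'=\e\psi/2$.

\subsection{Adding one stack}

\begin{proposition}\label{Pstep}
There is $\e_0>0$ such that the following holds for $0<\e\le\e_0$. If there is an $\e$-configuration with gain $\Gamma$, then there is one with gain at least $(1+\frac12\e G(\xi_0))\Gamma$.
\end{proposition}

\begin{proof}
We use small constants $\sigma$, $\eta$ and $\e_0$, chosen in this order. They do not depend on the given configuration. The last parameter is a large number $\Lambda$. We write $o(1)$ for quantities that tend to zero uniformly as $\Lambda\to\infty$, and $C'$ for constants independent of $\Lambda$. Put
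\[
\lambda=1+\e G(\xi_0),\qquad D=\frac1{\alpha\beta\e}.
\]
By \eqref{sym} we may give the old configuration the base $\lambda$ and then shrink it by the factor $\Lambda$. It now occupies $[-W_1,0]$ with $W_1=o(1)$, and its signal satisfies $\omega'\le C'/(\Lambda t^2)$. The new medium consists of the old one and a copy of $m_0$ placed on $[-D-W_0,-D]$.

\medskip\noindent$\bullet$ (Step 1: The new outgoing signal.) For $\xi\le\xi_0$ define
\[
\tau(\xi)=-\int_\xi^{\xi_0}(j_0+\eta),\qquad F(\tau(\xi))=\frac{\e g(\xi)}{j_0(\xi)+\eta}.
\]
Then $F$ is defined on $(-\infty,0]$ and $\ln F$ is Lipschitz. We have $F(t+s)/F(t)\to1$ as $t\to-\infty$, locally uniformly in $s$, and
\begin{equation}\label{F}
\int_{-\infty}^{\tau(\xi)}F=\e G(\xi),\qquad\psi/C'\le F\le C'\psi,\qquad|t|F\le C\e/\eta.
\end{equation}
Define the new signal by
\[
\tilde\omega'=\max\{\omega',F\},\qquad\tilde\omega(0)=\omega(0),
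\]
and take $l=-1$ on $x=0$. Since $\int F=\lambda-1$, the new base is
\[
w_*=\tilde\omega(-\infty)=1+\int_{-\infty}^0\min\{\omega',F\}=1+o(1).
\]
Hence the new gain is $\lambda\Gamma/w_*\ge(1+\frac12\e G(\xi_0))\Gamma$ for large $\Lambda$.

Before shrinking, $\omega'$ and $r_t(-W,\cdot)$ were positive and continuous, and shrinking multiplies them by $\Lambda$. We can therefore choose $t_\Lambda<0$, with $t_\Lambda\to0$ and $\Lambda t_\Lambda\to-\infty$ slowly enough, so that
\begin{equation}\label{steep}
\min_{[2t_\Lambda,0]}\omega'\to\infty,\qquad\min_{[t_\Lambda,0]}r_t(-W_1,\cdot)\to\infty.
\end{equation}
Then $\tilde\omega=\omega$ on $[2t_\Lambda,0]$. For $t\le t_\Lambda$ we have $|t|\tilde\omega'\le o(1)+C\e/\eta$. Finally, $\omega'(t)>F(t)$ is possible only for $t=o(1)$. So $\tilde\omega$ satisfies (C2).

\medskip\noindent$\bullet$ (Step 2: Crossing the old medium.) For $t\ge t_\Lambda$ we keep the old solution on $[-W_1,0]$. For $t\le t_\Lambda$ we solve sideways from the new data. Let $S$ be given by Lemma \ref{Llin} for the old medium before shrinking. For $t\le t_\Lambda$,
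\[
\tilde\omega'(t)/\Lambda=o(1),\qquad\tilde\omega'(t+s)=(1+o(1))\tilde\omega'(t)\quad\text{for }|s|\le S/\Lambda.
\]
Apply that lemma in the unshrunk variables with $\mathcal F=\{1\}$, for which $\Phi\equiv(1,1)$. It gives a solution with $(w_t,u_t)=\tilde\omega'(t)\big((1,1)+o(1)\big)$. Near $t=t_\Lambda$ this solution agrees with the old one, because the data agree on $[2t_\Lambda,0]$. In particular,
\begin{equation}\label{transp}
r_t=(2+o(1))\tilde\omega',\qquad l_t=o(1)\tilde\omega'\qquad\text{on }x=-W_1,\ t\le t_\Lambda.
\end{equation}
Together with (C3) for the old configuration, this shows that on the whole line $x=-W_1$
\begin{equation}\label{line}
r_t>0,\qquad r=1+O(\e),\qquad l=-1+O(\e),\qquad\beta|t||l_t|\le1.9\lambda.
\end{equation}

\medskip\noindent$\bullet$ (Step 3: Labelling the characteristics.) Label the points of the line $x=-W_1$ by $\xi\le\xi_1$, where
\begin{equation}\label{label}
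r=2w_*-1+2\e G(\xi)
\end{equation}
and $\xi_1$ corresponds to $t=0$. The base value of $r$ in the old configuration is $2\lambda-1$. So (C3) gives
\[
0<G(\xi_1)-G(\xi_0)\le1.05\lambda+o(1)<1.14<G(2)-G(\xi_0).
\]
Thus the labelling is well defined, and $\xi_0<\xi_1<2$. This is where the amplification of Section \ref{S3} is used.

Put $j(\xi)=dt/d\xi=2\e g(\xi)/r_t>0$. We claim that for large $\Lambda$
\begin{equation}\label{j}
|j(\xi)-j_0(\xi)|\le2\eta.
\end{equation}
If $t\ge t_\Lambda$, then $j=o(1)$ by \eqref{steep}. Also $r\ge2\lambda-1$, so $\xi\ge\xi_0-o(1)$ and $j_0(\xi)=o(1)$.

Now let $t\le t_\Lambda$, and write $t=\tau(\bar\xi)$. We have
\[
\int_{-\infty}^t\omega'\le\frac{C'}{\Lambda|t|}=o(1)\int_{-\infty}^tF.
\]
Integrating \eqref{transp} and using \eqref{F}, we get $G(\xi)=(1+o(1))G(\bar\xi)$. The quotient $g'G/g^2$ is bounded on $(-\infty,2]$. Hence $g(\xi)=(1+o(1))g(\bar\xi)$, and
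\[
j(\xi)=(1+o(1))\,(j_0(\bar\xi)+\eta)\,\frac{F(t)}{\tilde\omega'(t)},\qquad j_0(\xi)=j_0(\bar\xi)+o(1).
\]
This gives \eqref{j} when $\tilde\omega'(t)=F(t)$. Otherwise $t=o(1)$, so $j_0(\bar\xi)=o(1)$ and $0<j\le\eta+o(1)$. The claim follows.

Since $j_0(\xi_1)=0$, the formula $j(\xi)=j_0(\xi)+j(\xi_1)$ for $\xi\ge\xi_1$ extends $j$ to a positive continuous function that satisfies \eqref{j} on $\R$. Define
\[
X(\xi)=-W_1\quad(\xi\le\xi_1),\qquad X(\xi)=-W_1-w(-W_1,0)^\beta\int_{\xi_1}^\xi j\quad(\xi\ge\xi_1).
\]
For $\xi\ge\xi_1$, prescribe $r$ at the point $(X(\xi),0)$ by \eqref{label}. These data on $t=0$ are compatible to first order with those on $x=-W_1$.

\medskip\noindent$\bullet$ (Step 4: Crossing the gap.) Apply Lemma \ref{Lgap} on $[-D,-W_1]\times(-\infty,0]$. The data give $w=1+O(\e)$ there.

Label the $l$-characteristics by their starting time $s\le0$. Such a characteristic travels a distance at most $(1+C\e)|s|$ before time $0$. By \eqref{Jac} and \eqref{line}, its Jacobian is at least $1-0.95-C\e\ge1/25$.

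For the $r$-characteristics, the Jacobian at the starting point is $(1+O(\e))j(\xi)$, on either part of the boundary. So \eqref{Jac} gives
\begin{equation}\label{Jr}
J(x,\xi)=(1+O(\e))j(\xi)+(1+O(\e))\,\frac{g(\xi)}\alpha\,\frac{X(\xi)-x}D.
\end{equation}
If $g(\xi)\ge0$, then $J\ge j/2$. If $g(\xi)<0$, then $j\ge1+|g|/\alpha-2\eta$ and $0\le X-x\le D$, so $J\ge1/2$. Since $\inf j>0$, the solution exists in the whole gap.

On $x=-D$ the labels range over $\xi\le\xi_2$, where $X(\xi_2)=-D$. Write $t(\xi)=t(-D,\xi)$. We have $|g(\xi)X(\xi)|\le C$ and $1/D=O(\e)$. Hence \eqref{j} and \eqref{Jr} give $J(-D,\xi)=j+g/\alpha+O(\e)$, and
\begin{equation}\label{out}
|t'(\xi)-1|\le3\eta,\qquad r_t(-D,t(\xi))=\frac{2\e g(\xi)}{t'(\xi)},\qquad t(\xi_1)=-(1+O(\e))D.
\end{equation}
The $l$-characteristic through $(-D,t(\xi))$ starts at a time $s\le t(\xi)-D/2$. Then $s\le t_\Lambda$, $\tilde\omega'(s)=F(s)$ and $1+|\xi|\le C'|s|$. By \eqref{transp} and the lower bound for its Jacobian,
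\begin{equation}\label{outl}
l_t(-D,t(\xi))=o(1)\psi(\xi).
\end{equation}

\medskip\noindent$\bullet$ (Step 5: Crossing the new stack.) Let $S$ now be given by Lemma \ref{Llin} for $m_0$. Extend the data on $x=-D$ to $0\le t\le S$ by continuing $t(\xi)$ and $l$ linearly and defining $r$ by \eqref{label}. From \eqref{out}, \eqref{outl} and $|g'|\le C\psi$ we obtain, for $\xi\le\xi_2$ and $|s|\le S$,
\[
\big|(w_t,u_t)(-D,t(\xi)+s)-\e g(\xi+s)(1,1)\big|\le C\eta\,\e\psi(\xi).
\]
The functions $g(\xi+\cdot)/\psi(\xi)$ are uniformly bounded and uniformly Lipschitz on $[-S,S]$. They therefore lie in a compact set $\mathcal F$ that depends only on $g$ and $S$. Apply Lemma \ref{Llin} with $h=\e\psi(\xi)$ and $w_0=1$. If $\eta$ and $\e_0$ are small in terms of $\sigma$, we get a solution on $[-D-W_0,-D]\times(-\infty,0]$ with
\[
|r_t-2\e\cA g(\xi)|+|l_t-2\e\cB g(\xi)|\le\sigma\e\psi(\xi)\qquad\text{at }(-D-W_0,\,t(\xi)).
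\]
Take $\sigma<2c_0$ small. By Proposition \ref{Pamp} and \eqref{out}, on $x=-D-W_0$ we have $r_t>0$ and
\[
\int r_t\,dt\le(1+3\eta)(2.02+\pi\sigma)\e\le2.05\,\e,\qquad\int|l_t|\,dt\le\tfrac12C_0\e.
\]
Furthermore,
\[
\beta|t||l_t|\le\beta\e\big((1+C\e)D+2|\xi-\xi_1|\big)\big(2|\cB g|+\sigma\psi\big)\le1.8+2\sigma+C\e\le1.85.
\]
Since $w_*=1+o(1)$, these bounds give (C3).

The three pieces have common values and common time derivatives on the lines where they meet. By \eqref{E} they form a $C^1$ solution. In each piece $(w_t,u_t)\to0$ uniformly as $t\to-\infty$, and hence so do the $x$-derivatives. This gives (C1) and completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{T2}}
Fix $\e\le\e_0$, as small as we wish. Iterating Proposition \ref{Pstep}, we obtain an $\e$-configuration with base $1$ and with $\omega(0)$ as large as we wish. We first extend it to $\R\times(-\infty,0]$.

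For $x\ge0$ we take the simple wave
\[
w=\omega(s),\quad u=w-1\qquad\text{on the line }x=\omega(s)^\beta(t-s),\quad s\le t\le0.
\]
By (C2), $\partial_s[\omega^\beta(t-s)]\le-\omega^\beta/2$, so this is a $C^1$ solution.

For $x\le-W$ we prescribe $r(x,0)$ to be nonincreasing in $x$, compatible at the corner, constant near $-\infty$, and of oscillation at most $\e$. Then $w=1+O(\e)$. The $r$-Jacobian is bounded below because $r_0'\ge0$. The $l$-Jacobian is at least $1/25$, as in Step 4. So Lemma \ref{Lgap} applies on every interval $[x_1,-W]$.

Consider this solution at time $-T$, with $T$ large. On $x\le-W$, the function $r$ is monotone with values in $[1,1+3.1\e]$, and $l+1$ has amplitude and variation at most $C_0\e$. On $x\ge-W$, the amplitude and the variation of $(w-1,u)$ tend to zero as $T\to\infty$, by (C1) and (C2). Hence we can fix $T$ so that
\begin{equation}\label{data}
\|(w-1,u)(\cdot,-T)\|_{L^\infty}+\|(w,u)(\cdot,-T)\|_{BV}\le C\e.
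\end{equation}
The gradient at time $-T$ tends to zero as $|x|\to\infty$.

Multiply $(w-1,u)(\cdot,-T)$ by $\chi(x/L)$, where $\chi\in C_c^\infty$ equals $1$ on $[-2,2]$. In $|x|\ge L/2$ the new data have a gradient that tends to zero as $L\to\infty$, and $m=1$ there. So for large $L$ no singularity forms in that region within time $T$. By finite speed of propagation, the new solution exists on $\R\times[-T,0]$ and equals the old one for $|x|\le L$. The bound \eqref{data} persists with a larger $C$.

Finally we mollify the data. By Lemma \ref{Lstab} we obtain a $C^\infty$ solution on the same strip whose value at $(0,0)$ is arbitrarily close to $(\omega(0),\omega(0)-1)$. Since $m(0)=1$ and $\omega(0)$ is arbitrarily large, \eqref{vars} gives \eqref{large} after a translation in time. By \eqref{vars} and \eqref{data}, the left side of \eqref{small} is as small as we wish if $\delta$ in Proposition \ref{Pamp}, and then $\e$, are small enough. \qed

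\section{Instability for the Navier-Stokes equation}\label{S5}

Let \eqref{NS}$_\nu$ denote \eqref{NS} with $(\mu,\kappa)$ replaced by $(\nu\mu,\nu\kappa)$. If $Z^\nu$ solves \eqref{NS}$_\nu$, then $Z^\nu(\nu x,\nu t)$ solves \eqref{NS}. Throughout this section $Z^0$ is a smooth Euler flow on $\R\times[0,T]$ that equals $\bar Z$ for large $|x|$. The two lemmas below are standard, and we include their short proofs.

\subsection{Vanishing dissipation}

\begin{lemma}\label{Lvv}
For small $\nu>0$, the solution of \eqref{NS}$_\nu$ with data $Z^0(\cdot,0)$ satisfies $\|Z^\nu-Z^0\|_{H^2}\le C\sqrt\nu$ on $[0,T]$.
\end{lemma}

\begin{proof}
Write $Z=Z^\nu$, $Y=Z-Z^0$ and $Y'=(u-u^0,\theta-\theta^0)$. The system has the form
\[
Z_t+A(Z)Z_x=\nu(0,\mathcal N),\qquad\mathcal N=B(Z)(u,\theta)_{xx}+Q(Z,Z_x).
\]
Here $B$ is diagonal and positive, and $Q$ is quadratic in $Z_x$. The matrix $A^0=\operatorname{diag}(p/v,1,c_v/\theta)$ makes $A^0A$ symmetric. Put $E=\sum_{k\le2}\int\partial_x^kY\cdot A^0(Z)\partial_x^kY$.

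As long as $E$ stays below a small fixed constant, $Z$ lies in a compact set of states and $Z_x$ is bounded in $H^1\cap L^\infty$. Then
\[
\|\mathcal N\|_{L^2}+\|\mathcal N_x-BY'_{xxx}\|_{L^2}\le C,\qquad\|Z_t\|_{L^\infty}\le C+C\nu\|Y'_{xxx}\|_{L^2}.
\]
Differentiate the equation for $Y$ up to twice. The hyperbolic terms contribute at most $CE$, by symmetry. In the terms containing derivatives of $\mathcal N$ we integrate by parts once. This gives
\[
E'+c\nu\|Y'_{xxx}\|_{L^2}^2\le CE+C\nu.
\]
Since $E(0)=0$, the lemma follows from Gronwall's inequality and continuity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Take $Z^0$ from Theorem \ref{T2}, with $M+1$ in place of $M$. By Lemma \ref{Lvv}, $Z^\nu$ satisfies \eqref{large} for small $\nu$. The solution $Z^\nu(\nu x,\nu t)$ of \eqref{NS} therefore satisfies \eqref{large} at time $T/\nu$. Its data $Z^0(\nu x,0)$ satisfy \eqref{small}, which is invariant under dilation. Their $k$-th derivative has $L^s$ norm $O(\nu^{k-1/s})$, which tends to zero for $k\ge1$ and $s>1$.
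\end{proof}

\subsection{Data without bounded solutions}
For $\nu=0$, a solution means a weak solution that satisfies the entropy inequality $(c_v\ln\theta+K\ln v)_t\ge0$, with the initial data included in the weak formulation. For $\nu>0$ it means a classical solution.

\begin{lemma}\label{Lloc}
Let $\mathcal K\subset\{v>0,\theta>0\}$ be compact, with $Z^0(0,T)\notin\mathcal K$. There are $L,\nu_0>0$ such that, for $0\le\nu\le\nu_0$, no solution of \eqref{NS}$_\nu$ on $\R\times[0,T]$ takes its values in $\mathcal K$ and has data equal to $Z^0(\cdot,0)$ on $[-L,L]$.
\end{lemma}

\begin{proof}
Suppose that $Z$ is such a solution. We use the relative entropy method of Dafermos \cite{D} and DiPerna \cite{Di}. With $\phi(s)=s-1-\ln s$, put
\[
\mathcal E=\tfrac12(u-u^0)^2+K\theta^0\phi(v/v^0)+c_v\theta^0\phi(\theta/\theta^0).
\]
This quantity is comparable to $|Z-Z^0|^2$. The conservation laws and the entropy balance give
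\[
\mathcal E_t+\mathcal Q_x+c\nu(u_x^2+\theta_x^2)\le C\mathcal E+C\nu,
\]
where
\[
\mathcal Q=(p-p^0)(u-u^0)-\nu\mu\frac{(u-u^0)u_x}v-\nu\kappa\frac{(\theta-\theta^0)\theta_x}{v\theta}.
\]
The constants depend only on $Z^0$ and $\mathcal K$. Test with $\chi^2$, where $\chi=(e^{-|x|/2}-e^{-L/2})_+$. We have $|(\chi^2)'|\le\chi^2+e^{-L/2}\chi$, and the viscous part of the flux is absorbed by Young's inequality. Gronwall's inequality gives
\[
\int\chi^2\mathcal E\,dx\le C(\nu+e^{-L/2})\qquad\text{for a.e. }t\le T.
\]
But $Z^0$ stays away from $\mathcal K$ near $(0,T)$. So for $t$ near $T$ and large $L$, the left side has a positive lower bound independent of $L$ and $\nu$. This is a contradiction when $L$ is large and $\nu$ is small.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
Let $\mathcal K_k=\{1/k\le v,\theta\le k,\ |u|\le k\}$. Theorem \ref{T2} gives flows $Z^k$ on $\R\times[0,T_k]$ with initial amplitude at most $\delta/k$ and $Z^k(0,T_k)\notin\mathcal K_k$. Let $L_k$ and $\nu_k$ be given by Lemma \ref{Lloc}. Enlarge $L_k$ so that $Z^k(\cdot,0)-\bar Z$ is supported in $(-L_k,L_k)$. For disjoint intervals $I_k=[x_k-\lambda_kL_k,\,x_k+\lambda_kL_k]$, define
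\[
Z_0(x)=Z^k\Big(\frac{x-x_k}{\lambda_k},0\Big)\quad\text{on }I_k,\qquad Z_0=\bar Z\quad\text{elsewhere}.
\]

For (1), take $x_k=2^{-k}$, and take $\lambda_k$ so small that the $I_k$ are disjoint and $\lambda_kT_k\to0$. Then $Z_0$ is continuous. A bounded entropy solution on $\R\times[0,T]$ would take its values in $\mathcal K_k$ for all large $k$. Rescaling it around $x_k$ contradicts Lemma \ref{Lloc} with $\nu=0$.

For (2), take $\lambda_k=1/\nu_k$, and let $x_k\to\infty$ so fast that the $I_k$ are disjoint. Then $Z_0$ is smooth and tends to $\bar Z$ at infinity. A bounded global solution of \eqref{NS}, rescaled around $x_k$, would solve \eqref{NS}$_{\nu_k}$ with values in $\mathcal K_k$ for large $k$. This again contradicts Lemma \ref{Lloc}.
\end{proof}

\end{document}
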